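\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,amscd,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The equivariant Floer homotopy type of the cotangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We attach a finite spectrum to every compact isolated set of Floer cylinders in a stably polarized exact symplectic manifold. The construction uses Conley indices, and needs neither gluing nor transversality. For an autonomous Hamiltonian and almost complex structure it yields a genuine $S^1$-spectrum. For regular data it has one cell for each periodic orbit, and its cellular chain complex is the Floer complex. We then prove that for any closed manifold $M$, orientable or not, the resulting Floer homotopy type of $T^*M$ is $\Sigma^\infty(LM_+)$ as a genuine equivariant spectrum. For convex Hamiltonians the equivalence holds at every regular action level, and for the kinetic energy it intertwines the cyclotomic maps. Cohen's equivalence was nonequivariant, and C\^ot\'e and Kartal's is a Borel equivalence.
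\end{abstract}

\tableofcontents

\section*{Introduction}

With suitable signs, the Floer homology of the cotangent bundle of a closed manifold $M$ is the homology of the free loop space $LM$. This is due to Viterbo \cite{V2}; see also \cite{SW,AS,Ab}. Cohen \cite{C} lifted it to stable homotopy theory. Assuming two gluing statements, he applied the flow category construction of \cite{CJS} to obtain a spectrum with one cell for each periodic orbit, and identified this spectrum with $\Sigma^\infty(LM_+)$. Smooth structures of the required kind were later constructed by Large \cite{L}, and Blakey \cite{B} proved the equivalence for all closed $M$.

The loop space has more structure than these theorems detect. The circle $\T=\R/\mathbb Z$ acts on it, and iteration identifies $LM$ with the fixed set of each finite subgroup $C_k$. Thus $\Sigma^\infty(LM_+)$ is a genuine $\T$-spectrum, and is cyclotomic \cite{HM}. C\^ot\'e and Kartal \cite{CK} proved a Borel equivariant version of Cohen's theorem for stably framed $M$. Their Floer spectrum is free, so it does not see the fixed sets. Rezchikov \cite{R} constructed genuine $C_k$-equivariant Floer spectra and a $p$-cyclotomic structure. He left the genuine action of the whole circle open, and predicted its geometric fixed points. The purpose of this paper is to construct such an action and to prove Cohen's theorem in genuine equivariant form.

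Let $G\subset\T$ be a closed subgroup, and let $(X,\omega=d\theta)$ be an exact symplectic manifold with a \emph{stable polarization}, that is, a stable isomorphism $TX\cong\Lambda\otimes\C$ with $\Lambda$ a real virtual bundle. Suppose that the Hamiltonian $H_t$ and the compatible almost complex structure $J_t$ are invariant under translation of $t$ by $G$. A \emph{Floer set} is a compact, $G$-invariant, isolated set of loops swept out by Floer cylinders (Definition \ref{set}). The main example consists of all cylinders in an action window, when these satisfy a $C^0$ bound. We write $\Phi^\Gamma$ for geometric fixed points.

\begin{theorem}\label{general}
Each Floer set $S$ determines, up to equivalence, a finite genuine $G$-spectrum $Z(S)$ with the following properties.
\begin{enumerate}
\item[(a)] $Z(S)$ is invariant under continuation of $(H,J,S)$.
\item[(b)] If $c$ is not the action of a periodic orbit in $S$, there is a cofibre sequence $Z(S_{\le c})\to Z(S)\to Z(S_{\ge c})$. Here $S_{\le c}$ and $S_{\ge c}$ are swept out by the cylinders in $S$ lying entirely below, respectively above, action $c$.
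\item[(c)] If $C_k\subset G$, then $\Phi^{C_k}Z(S)\simeq Z(S^{C_k})$ as $G/C_k$-spectra, where $S^{C_k}$ is regarded as a Floer set for $(\frac1kH_{t/k},J_{t/k})$. If $G=\T$, then $\Phi^\T Z(S)$ is the relative Thom spectrum $X_1^{-\Lambda}/X_0^{-\Lambda}$, where $(X_1,X_0)$ is an index pair for $S^\T\subset X$ under the upward gradient flow of $H$.
\item[(d)] Suppose that $G$ is trivial, the periodic orbits in $S$ are nondegenerate, and the cylinders in $S$ are regular. Then $Z(S)$ has one cell for each orbit $x$, of dimension the Conley--Zehnder index $\mu(x)$. If no broken cylinder in $S$ joins $x$ to $y$, the relative attaching map of their cells is the Pontrjagin--Thom class of a stable framing of the closed moduli space $\cM(x,y)$. In particular the cellular chain complex is the Floer complex of $S$, with the signs given by these framings.
\end{enumerate}
\end{theorem}

For example, let $W$ be a $2d$-dimensional Liouville domain with $\Lambda$ trivial. Take an autonomous $H$ which is radial, increasing and superlinear outside $W$, an autonomous $J$ of contact type, and all cylinders below a large regular action level. Then $(X_1,X_0)=(W,\p W)$, so by Atiyah duality $\Phi^\T Z(S)\simeq\Sigma^dF(\Sigma^\infty W_+,\mathbb S)$. Up to the grading convention, this is the formula predicted in \cite{R}.

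Now let $M$ be a closed Riemannian manifold, and polarize $T^*M$ by $\Lambda=TM$. We impose the growth conditions of \cite{AS,C}: for some positive constants $c$ and $C$,
\begin{itemize}
\item[\bf(H1)] $p\cdot\p_pH-H\ge c|p|^2-C$,
\item[\bf(H2)] $|\nabla_qH|\le C(1+|p|^2)$ and $|\p_pH|\le C(1+|p|)$.
\end{itemize}
Of $J$ we ask only that it be bounded in the Sasaki metric. Nothing is assumed to be nondegenerate or generic. For each regular value $a$ of the action, the finite energy cylinders of action at most $a$ sweep out a Floer set $S^a$. Put $Z^a=Z(S^a)$ and $Z(T^*M)=\operatorname{hocolim}_aZ^a$.

\begin{theorem}\label{main}
There is an equivalence of genuine $G$-spectra
$$\Psi:\Sigma^\infty_G(LM_+)\xrightarrow{\ \simeq\ }Z(T^*M).$$
In particular, for autonomous $H$ and $J$ it is an equivalence of genuine $\T$-spectra.
\end{theorem}

For convex Hamiltonians the whole action filtration can be identified.

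\begin{theorem}\label{filtered}
Let $H$ be the Legendre transform of a Lagrangian $L$ satisfying the convexity and growth conditions (L1), (L2) of \cite{AS}, and let $\cE(\gamma)=\int L(t,\gamma,\dot\gamma)\,dt$. Then $\Psi$ is induced by equivalences of genuine $G$-spectra
$$\Psi^a:\Sigma^\infty_G\{\cE\le a\}_+\xrightarrow{\ \simeq\ }Z^a,$$
defined for all regular values $a$ and natural in $a$.
\end{theorem}

For $H=\frac12|p|^2$ and $G=\T$, Theorem \ref{general}(c) and a rescaling of the fibres give equivalences $r_k:Z^a\to\Phi^{C_k}Z^{k^2a}$. Here $\T/C_k$ is identified with $\T$.

\begin{theorem}\label{cyclo}
For every $k\ge1$ and every $a$ such that $k^2a$ is regular, the following square of $\T$-spectra commutes up to homotopy. Its top arrow is $k$-fold iteration.
$$\begin{CD}
\Sigma^\infty_\T\{\cE\le a\}_+ @>\simeq>> \Phi^{C_k}\Sigma^\infty_\T\{\cE\le k^2a\}_+\\
@V\Psi^aVV @VV\Phi^{C_k}\Psi^{k^2a}V\\
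Z^a @>>r_k> \Phi^{C_k}Z^{k^2a}
\end{CD}$$
\end{theorem}

So the cyclotomic structure of the loop space, carried to $Z(T^*M)$ by $\Psi$, restricts on each action level to the maps defined by Floer theory.

\medskip
\noindent{\bf Remark.} We bypass the gluing assumptions of \cite{C}; we do not prove them. Beyond Theorem \ref{general}(d), we do not compare $Z(S)$ with the flow category spectra of \cite{C,L,CK,R}. For $T^*M$ the underlying spectra agree, because both are $\Sigma^\infty(LM_+)$. Also, Theorem \ref{cyclo} is a statement in the homotopy category at each level, and we do not construct higher coherences for the $r_k$.

\medskip
The method is to embed $X$ in $\R^{2N}$ and to use the polarization to add a large hyperbolic Hamiltonian in the normal directions. This makes $S$ a Floer set in $\R^{2N}$, where one can truncate Fourier series. Finite dimensional reduction of the action goes back to Conley and Zehnder \cite{CZ1}, and our passage from Galerkin approximations to equivariant spectra follows Manolescu \cite{M}. For cotangent bundles, Viterbo \cite{V1} and Kragh \cite{K} used Conley indices of a discretized action. Those models do not involve Floer cylinders, and discretizing breaks the circle symmetry. The large antilinear term in Lemma \ref{vanish} is a device of Taubes \cite{T}, and Seidel and Smith \cite{SS} used a real structure on a normal bundle for a related purpose. In the computation for $T^*M$ we borrow the adiabatic scaling of \cite{SW}, and the comparison of Hamiltonian and Lagrangian actions from \cite{AS}.

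Section 1 treats Floer's equation in $\R^{2N}$. Section 2 reduces the general case to this one and proves Theorem \ref{general}. Section 3 proves Theorems \ref{main}, \ref{filtered} and \ref{cyclo}.

\section{The finite dimensional theory}

\subsection{Conley indices}

We use the following standard facts \cite{Co,S1,F,Ge}. A compact isolated invariant set of a smooth $G$-flow on a representation has an invariant index pair. The quotient of the pair, the Conley index, is well defined up to canonical $G$-homotopy equivalence and has the type of a finite $G$-CW complex. Continuation along a path of flows gives an equivalence which depends only on the homotopy class of the path. Products of flows give smash products. An attractor--repeller pair gives a cofibre sequence, natural under continuation. The $\Gamma$-fixed set of an index pair is an index pair for the flow on the $\Gamma$-fixed subspace.

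The next lemma is taken from \cite[\S2]{K}.

\begin{lemma}\label{slab}
Let $A$ be a smooth invariant function on an orthogonal representation, with regular values $a_0<a$. Suppose that $|\nabla A|\ge1$ on $A^{-1}[a_0,a]$ outside a compact set. Then the set of bounded downward gradient lines in $A^{-1}[a_0,a]$ has Conley index $\{A\le a\}/\{A\le a_0\}$. This identification is compatible with increasing $a$, and with continuation in families satisfying the hypotheses uniformly.
\end{lemma}

\begin{proof}
Let $\psi$ be the flow of $-\nabla A/(1+|\nabla A|)$, and put $X_1=\{A\ge a_0,\ A\circ\psi_{-T}\le a\}$. For large $T$, every flow segment of duration $T$ in $A^{-1}[a_0,a]$ meets the given compact set. Hence $X_1$ is compact, and $(X_1,X_1\cap\{A=a_0\})$ is an index pair. The flow, stopped at level $a_0$, deforms $\{A\le a\}$ into $X_1\cup\{A\le a_0\}$ and preserves this subset. The construction is equivariant and works with parameters.
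\end{proof}

\subsection{Galerkin approximation of Floer's equation}

It is convenient to replace $J$ by an arbitrary metric. A \emph{Floer datum} on $X$ is a Hamiltonian $H_t$ and a loop of Riemannian metrics $g_t$, both $G$-invariant in $t$. Its action is $A(u)=\int u^*\theta-H\,dt$. A \emph{Floer cylinder} is a smooth map $u:\R\times\T\to X$ such that
\begin{equation}\label{floer}
g_t(\p_su,\xi)+\omega(\xi,\p_tu)-dH_t(\xi)=0\quad\text{for all }\xi\in T_uX.
\end{equation}
This is the downward gradient equation of $A$. For $g=\omega(\cdot,J\cdot)$ it is the usual equation $\p_su=J(\p_tu-X_H)$. We write $u(s)$ for the loop $u(s,\cdot)$, and $\|\cdot\|_l$ for the norm of the Sobolev space $L^2_l(\T)$, with $\|\cdot\|=\|\cdot\|_0$. The letters $c$ and $C$ in estimates denote positive constants which may change from line to line.

\begin{definition}\label{set}
A \emph{Floer set} is a $G$-invariant, $C^\infty$-compact set $S$ of loops such that:
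\begin{enumerate}
\item every loop of $S$ lies on a Floer cylinder $u$ with $u(\R)\subset S$;
\item $S$ has an $L^2_2$-neighbourhood $B$ such that every Floer cylinder with $u(\R)\subset B$ has $u(\R)\subset S$.
\end{enumerate}
A \emph{continuation} is a compact family of data and sets whose union satisfies these conditions in the product of the loop space with the parameter space.
\end{definition}

For the rest of this section $X=\R^{2N}=\C^N$, with coordinates $u=Q+iP$ and $\theta_0=P\cdot dQ$. Put $b=g^{-1}$. Equation (\ref{floer}) reads $\p_su+b(t,u)(i\p_tu-\nabla H(t,u))=0$.

Let $U_n$ be the representation of $G$ on the $\R^N$-valued trigonometric polynomials of degree at most $n$. Let $V_n=U_n\oplus iU_n$, and let $\pi_n$ be the Fourier projection, with $\pi_\infty=1$. Put $\sigma(Q,P)=(-Q,P)$ and
$$A^0(u)=\tfrac12\ip{i\p_tu-\sigma u}{u}=\int P\cdot\dot Q+\tfrac12(|Q|^2-|P|^2)\,dt.$$
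Define
$$A_n(u)=A(\pi_nu)+A^0(u-\pi_nu),\qquad b_n(u)=\pi_n\,b(t,\pi_nu)\,\pi_n+(1-\pi_n),\qquad F_n=b_n\nabla A_n.$$
Thus $\p_su+F_\infty(u)=0$ is Floer's equation. For $m\ge n$ the field $F_n$ is tangent to $V_m$. There it is the product of a gradient field of $A|V_n$ and the linear field $\nabla A^0$ on $V_m\ominus V_n$.

\begin{lemma}\label{reg}
Let $F$ be a finite convex combination of the $F_k$ with $n\le k\le\infty$. Let $u$ be a smooth solution of $\p_su+F(u)=0$ with $\sup_s\|u(s)\|_2\le C_0$. Then each derivative of $u$ is bounded by a constant independent of $n$, $F$ and $u$. A sequence of such solutions with $n\to\infty$ has a subsequence converging in $C^\infty_{loc}$ to a Floer cylinder.
\end{lemma}

\begin{proof}
The loops $\pi_ku(s)$ are uniformly bounded in $C^1$. So the corresponding convex combination $\mathbf b$ of the $b_k(u)$ satisfies $c\le\mathbf b\le C$ on $L^2$. Put $\xi=\p_t^lu$. The projections commute with $\p_t$, so Moser's product and commutator estimates give
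$$\p_s\xi+\mathbf b\,i\p_t\xi=e,\qquad\|e\|\le C(1+\|u\|_l).$$
Pair this with $i\p_t\xi$. Since $i\p_t$ is symmetric,
\begin{equation}\label{pair}
c\|\p_t\xi\|^2\le-\tfrac12\tfrac d{ds}\ip\xi{i\p_t\xi}+\|e\|\,\|\p_t\xi\|.
\end{equation}
Multiply by the square of a cutoff function of $s$ and integrate by parts. The result is
$$\int_{s-1}^{s+1}\|u\|_{l+1}^2\le C\int_{s-2}^{s+2}(1+\|u\|_l^2).$$
By induction all these integrals are bounded. The equation gives $\|\p_su\|_l\le C(1+\|u\|_{l+1})$, so $\sup_s\|u(s)\|_l$ is bounded for every $l$. The equation then bounds the $s$-derivatives. Finally, $F_k\to F_\infty$ in $L^2$, uniformly on sets bounded in $L^2_3$.
\end{proof}

Let $S$ be a Floer set, and choose $B$ in Definition \ref{set} closed, bounded and invariant. By Lemma \ref{reg}, for large $n$ every solution as above that stays in $B$ stays in any prescribed neighbourhood of $S$. Hence $B\cap V_m$ is an isolating neighbourhood for every convex combination of $-F_n,\dots,-F_m$. Let $S_n$ be the maximal invariant set of $-F_n$ in $B\cap V_n$, and let $I_n$ be its Conley index. Two choices of $B$ give the same $S_n$ for large $n$.

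The form $A^0$ is positive definite on $\{P=0\}$ and negative definite on $\{Q=0\}$. Therefore its negative eigenspace in $V_m\ominus V_n$ projects isomorphically onto the $P$-space $U_m\ominus U_n$. Linear continuation from $F_m$ to $F_n$ now gives
\begin{equation}\label{stab}
I_m\simeq I_n\wedge S^{U_m\ominus U_n}.
\end{equation}
These equivalences are transitive, as one sees from the convex combinations of three fields. They do not change if the terms $|Q|^2$ and $|P|^2$ in $A^0$ are given other positive weights. We may therefore define
$$Z(S)=\Sigma^{-U_n}\Sigma_G^\infty I_n\qquad(n\text{ large}).$$

\begin{proposition}\label{flat}
For Floer sets in $\R^{2N}$, this spectrum has properties (a), (b) and the first property in (c) of Theorem \ref{general}. The equivalence in (a) depends only on the homotopy class of the continuation, and it respects (b) and (c).
\end{proposition}

\begin{proof}
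Lemma \ref{reg} is uniform in compact families of data. A continuation of Floer sets thus gives, for large $n$, a continuation of the sets $S_n$. This proves (a).

In (b), the two subsets are isolated by $B\cap\{A\le c\}$ and $B\cap\{A\ge c\}$. For large $n$, Lemma \ref{reg} shows that $A$ is strictly decreasing at level $c$ along the solutions in $B$ of all the equations above. So we get attractor--repeller pairs compatible with (\ref{stab}).

For (c), the substitution $u(s,t)=v(ks,kt)$ identifies the Galerkin flow on $V_{kn}^{C_k}$ with that of $(\frac1kH_{t/k},g_{t/k})$ on $V_n$. It remains to use $\Phi^\Gamma(\Sigma^{-U}\Sigma^\infty I)=\Sigma^{-U^\Gamma}\Sigma^\infty I^\Gamma$.
\end{proof}

\section{The Floer theory of a polarized manifold}

\subsection{Thickenings}

Since $S$ is compact, we may replace $X$ by a relatively compact open subset whenever convenient. We represent a stable polarization by a real vector bundle $\nu$ and a symplectic trivialization $TX\oplus(\nu\otimes\C)\cong\C^N$, up to homotopy and the stabilization $\nu\mapsto\nu\oplus\R$. Thus $\Lambda=\R^N-\nu$. Give $\nu$ a metric and an orthogonal connection. On the total space of $\nu\otimes\C$, with fibre coordinate $w=x+iy$, put
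$$\tilde\theta=\theta+\ip y{\nabla x}.$$
The form $d\tilde\theta$ is symplectic near the zero section.

\begin{definition}
A \emph{thickening} is an open embedding $j$ of a neighbourhood of the zero section of $\nu\otimes\C$ into $\R^{2N}$, such that $j^*\theta_0-\tilde\theta$ is exact and $dj|X$ represents the polarization.
\end{definition}

\begin{lemma}\label{thick}
Thickenings exist. After stabilization, any two are joined by a path of thickenings.
\end{lemma}

\begin{proof}
Choose an embedding $Q:X\to\R^N$ and write $\theta=P\cdot dQ$. Then $e=(Q,P)$ is an embedding with $e^*\theta_0=\theta$. The space of symplectic linear injections into $\C^N$ becomes arbitrarily highly connected as $N$ grows. So after adding coordinates we can homotope the given trivialization to restrict to $de$ on $TX$. It then identifies the symplectic normal bundle of $e$ with $\nu\otimes\C$, and the symplectic neighbourhood theorem gives $j$. The closed form $j^*\theta_0-\tilde\theta$ vanishes on the zero section, so it is exact.

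If $e_0^*\theta_0-\theta$ and $e_1^*\theta_0-\theta$ are exact, the same holds for each embedding $(\cos\tau\cdot e_0,\sin\tau\cdot e_1)$. Two paths of this form join $(e_0,0)$ to $(0,e_1)$ and then to $(e_1,0)$. Repeat the first paragraph along this path, relative to its endpoints.
\end{proof}

Given a thickening and a number $R\ge2$, which we call the \emph{mass}, the \emph{thickened datum} is
$$\tilde H=H+\tfrac R2(|y|^2-|x|^2),\qquad\tilde g=g+|\nabla x|^2+|\nabla y|^2$$
near $X$, extended $G$-invariantly to $\R^{2N}$. The horizontal and vertical spaces are orthogonal for both $\tilde g$ and $d\tilde\theta$. Hence the vertical part of (\ref{floer}) is exactly
\begin{equation}\label{vert}
\cD w:=\nabla_sw+i\nabla_tw-R\sigma w=0,\qquad\sigma(x+iy)=-x+iy.
\end{equation}
The solutions with $w=0$ are the Floer cylinders of $X$.

For a map $z:\R\times\T\to X$, let $\Omega_z=[\nabla_s,\nabla_t]$ be the curvature of $z^*\nu$.

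\begin{lemma}\label{vanish}
There is a universal constant $\kappa>0$ with the following property. Suppose that
\begin{equation}\label{large}
\sup_D\|\Omega_z\|_{L^2(D)}<\kappa R,
\end{equation}
where $D$ runs over the discs of radius $1/R$ in the cylinder. Then $\cD:L^2_1\to L^2$ is invertible on the cylinder, and every $C^1$-bounded solution of (\ref{vert}) is zero.
\end{lemma}

\begin{proof}
The operators $\sigma$ and $i\sigma$ are parallel and symmetric. So when we expand $\|\cD\zeta\|^2$, the cross terms containing $R$ integrate to zero. The remaining cross term is a curvature term, and
$$\|\cD\zeta\|^2\ge\|\nabla\zeta\|^2+R^2\|\zeta\|^2-\int|\Omega_z|\,|\zeta|^2 .$$
The Sobolev inequality for $|\zeta|$ gives $\|\zeta\|^2_{L^4(D)}\le CR^{-1}\int_D(|\nabla\zeta|^2+R^2|\zeta|^2)$. Cover the cylinder by such discs with bounded overlap. For small $\kappa$ we get
$$\|\cD\zeta\|^2\ge\tfrac12(\|\nabla\zeta\|^2+R^2\|\zeta\|^2).$$
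The formal adjoint satisfies the same estimate, so $\cD$ is invertible. If $w$ is a bounded solution, then $\zeta=w/\cosh s$ satisfies $|\cD\zeta|\le|\zeta|$. Since $R\ge2$, this forces $\zeta=0$.
\end{proof}

\subsection{The spectrum of a Floer set}

Call $R$ \emph{large for} $S$ if (\ref{large}) holds for every cylinder in $S$. By compactness such $R$ exist, and they form an interval.

\begin{proposition}\label{isol}
If $R$ is large for $S$, then $j(S)$ is a Floer set for the thickened datum. The same holds for continuations.
\end{proposition}

\begin{proof}
Let $u_l$ be a cylinder for the thickened datum which stays within distance $1/l$ of $S$ in $L^2_2$. By Lemma \ref{reg}, any sequence of translates of the $u_l$ subconverges smoothly to a cylinder in $S$. So for large $l$ the projection of $u_l$ to $X$ satisfies (\ref{large}), and $u_l$ lies in $X$ by Lemma \ref{vanish}. It then lies in $S$, since $S$ is isolated in $X$. The argument is unchanged with a compact parameter.
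\end{proof}

We define $Z(S)=Z(j(S))$.

\begin{proof}[Proof of Theorem \ref{general}(a)--(c)]
For fixed $j$, the masses and extensions form a contractible set, so $Z(S)$ is canonically independent of them. Stabilizing $j$ multiplies the Galerkin flow by the linear flow of $-(i\p_t-R\sigma)$ in one new complex coordinate. As in (\ref{stab}), its unstable space projects isomorphically onto the new summand of $U_n$, so $Z(S)$ is unchanged. Lemma \ref{thick} and Proposition \ref{isol} now show that $Z(S)$ depends only on the polarization. Properties (a), (b) and the first part of (c) follow from Proposition \ref{flat}. In (c) the mass becomes $R/k$, which we may take to be large.

If $G=\T$, the flow on $V_n^\T=\R^{2N}$ near $X$ is the horizontal lift of the upward gradient flow of $H$, together with $(\dot x,\dot y)=(-Rx,Ry)$. The product of small disc bundles in $x$ and $y$ over an index pair $(X_1,X_0)$ gives the Conley index $X_1^\nu/X_0^\nu$. Desuspending by $U_n^\T=\R^N$ gives $X_1^{-\Lambda}/X_0^{-\Lambda}$.
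\end{proof}

\subsection{Cells and moduli spaces}

\begin{proof}[Proof of Theorem \ref{general}(d)]
Along $X$, the linearization of the thickened equation is the direct sum of the linearization in $X$ and $\cD$. By Lemma \ref{vanish}, the orbits in $S$ remain nondegenerate and the cylinders remain regular. So we may assume that $X=\R^{2N}$.

\smallskip
\emph{Critical points.} At an orbit $x$, the Hessians of the $A_n$ converge to the Hessian of $A$ in norm, as operators $L^2_1\to L^2$. By the implicit function theorem, $A_n$ has a unique critical point $x_n$ near $x$ for large $n$. It lies in $V_n$, and its Hessian has a uniformly bounded inverse. By Lemma \ref{reg} the $x_n$ converge smoothly to $x$, and they are all the rest points of $S_n$. The Morse index of $x_n$ in $V_n$ is $\dim U_n+\mu(x)$. This is the finite dimensional description of the Conley--Zehnder index \cite{CZ2}, taken in the trivialization supplied by the polarization.

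A sequence of nonconstant flow lines in $S_n$ from $x_n$ to $y_n$ subconverges to a possibly broken cylinder from $x$ to $y$. By regularity, this implies $\mu(x)>\mu(y)$. So for large $n$ the index decreases along all flow lines in $S_n$. Filtering by index gives $I_n$ a CW structure with one cell for each $x_n$.

\smallskip
\emph{Linear estimates.} Let
$$Y^1=L^2(\R,L^2_2)\cap L^2_1(\R,L^2_1),\qquad Y^0=L^2(\R,L^2_1).$$
Consider the affine space of paths from $x_n$ to $y_n$ modelled on $Y^1$. Identify these spaces for different $n$ by adding cutoff multiples of $x_n-x$ and $y_n-y$. Put $\cF_n(u)=\p_su+F_n(u)\in Y^0$. Since $L^2_1(\T)$ is an algebra and $F_n$ is affine in $\p_tu$, the first two derivatives of $\cF_n$ are bounded on bounded sets, uniformly in $n$. Also $\cF_n\to\cF_\infty$ pointwise, and the derivatives converge strongly.

Let $D_n$ be the derivative of $\cF_n$ at a Floer cylinder from $x$ to $y$. We claim that there are $C$ and $T$ such that, for large $n$, every convex combination $D$ of $D_n$ and $D_\infty$ satisfies
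\begin{equation}\label{semi}
\|\eta\|_{Y^1}\le C\bigl(\|D\eta\|_{Y^0}+\|\eta\|_{L^2([-T,T]\times\T)}\bigr).
\end{equation}
The argument for (\ref{pair}), applied to $\eta$ and $\p_t\eta$, gives this with $T=\infty$. Near either end, $D$ is close in norm to $\p_s+\mathbf bL$, where $L$ is the invertible Hessian of $A$ and $c\le\mathbf b\le C$. For $\eta$ supported there,
$$\int\ip{\p_s\eta+\mathbf bL\eta}{L\eta}\,ds\ge c\int\|L\eta\|^2\,ds.$$
Cutoff functions combine these two estimates into (\ref{semi}).

It follows that $D_n$ and $D_\infty$ have the same index. Choose bounded functionals $\lambda$ which form coordinates on $\ker D_\infty$. Then $(D_n,\lambda)$ has a uniformly bounded inverse for large $n$. Indeed it has index zero. If $\|\eta_n\|_{Y^1}=1$ and $(D_n,\lambda)\eta_n\to0$, then by (\ref{semi}) and Rellich's theorem a weak limit of the $\eta_n$ is a nonzero element of $\ker(D_\infty,\lambda)$, which is impossible.

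\smallskip
\emph{Moduli spaces.} Suppose that no broken cylinder joins $x$ to $y$. Fix translations by prescribing the action of $u(0)$. Then $\cM(x,y)$ is a compact submanifold of the path space. Apply the implicit function theorem in its normal directions, with the uniform bounds just proved. For large $n$, the normalized zeros of $\cF_n$ in a fixed neighbourhood of $\cM(x,y)$ are regular and form a manifold diffeomorphic to $\cM(x,y)$. They take values in $V_n$, because the higher modes obey a hyperbolic linear equation, and they lie in $S_n$ by interior estimates as in Lemma \ref{reg}.

There are no other flow lines from $x_n$ to $y_n$ in $S_n$. To see this, note that a sequence of them subconverges in $C^\infty_{loc}$ without breaking, so that their ends are uniformly close to $x_n$ and $y_n$. Near $x_n$ we have
$$\|\nabla A_n(u)\|^2\ge c|A_n(u)-A_n(x_n)|,\qquad\|\nabla A_n(u)\|\ge c\|u-x_n\|,$$
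and similarly near $y_n$. This gives uniform exponential decay in $L^2$, and hence in all norms by interpolation with Lemma \ref{reg}. So the convergence takes place in $Y^1$.

Thus the space of flow lines from $x_n$ to $y_n$ is transversally cut out and diffeomorphic to $\cM(x,y)$. By Franks' theorem \cite{Fr}, the relative attaching map is its Pontrjagin--Thom class, for the framing defined by the unstable spaces of $x_n$ and $y_n$. When $\mu(x)-\mu(y)=1$, this class is a signed count of $\cM(x,y)$; see also \cite{S2}.
\end{proof}

\section{The equivariant Floer homotopy type of $T^*M$ and the loop space}

Throughout this section $H$ satisfies (H1) and (H2). Integrating (H1) along rays gives $H\ge c|p|^2-C$. We allow any metric $g$ uniformly equivalent to the Sasaki metric $|dq|^2+|\nabla p|^2$, which includes $\omega(\cdot,J\cdot)$ for bounded $J$. We take $LM$ to consist of $L^2_1$ loops.

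\subsection{A priori estimates}

We need one estimate, in a form that applies both to $T^*M$ and to $T^*\R^N$, and also on long cylinders. Its first step is adapted from \cite{AS}.

\begin{lemma}\label{apriori}
Let $Y$ be $M$ or $\R^N$. Let $f\ge0$ be a proper function on $Y$ with $\sqrt f$ Lipschitz, and put $h=(|p|^2+f(q))^{1/2}$. Let $0<\eps\le1$, and let $(K,g)$ be a Floer datum on $T^*Y$ of period $1/\eps$. Suppose that $g$ is $C_0$-equivalent to the Sasaki metric and that
$$p\cdot\p_pK-K\ge C_0^{-1}h^2-C_0\eps^2,\qquad|dK|\le C_0(\eps+h+h^2).$$
Then every finite energy cylinder $u$ of action at most $C_0\eps$ satisfies
$$h(u)\le C\sqrt\eps,\qquad\|\nabla u\|_{L^4(D)}\le C\sqrt\eps\quad\text{for every unit disc }D.$$
Here $C$ depends only on $C_0$, $Y$, $f$ and $C^1$ bounds for $g$ on compact sets. For a compact family of such data, these cylinders are uniformly bounded in $C^\infty$.
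\end{lemma}

\begin{proof}
\emph{Step 1.} Let $\|\cdot\|$ be the $L^2$ norm on the circle of length $1/\eps$, and put $\delta(s)=\|\p_su(s)\|$. By (\ref{floer}), $|\p_tu-X_K|\le C|\p_su|$. Hence
$$A(u(s))=\int p\cdot(\p_tq-\p_pK)+(p\cdot\p_pK-K)\,dt\ge c\|h\|^2-C\delta^2-C\eps .$$
Since $\delta$ tends to zero along a sequence $s\to+\infty$, the action is at least $-C\eps$. Therefore $\int\delta^2\,ds\le C\eps$. The inequality also gives $\|h\|^2\le C(\eps+\delta^2)$, and $|\frac d{ds}\|h\||\le C\delta$. It follows that $\|h\|^2\le C\eps$ for every $s$. Next,
$$\|\p_tu\|\le C(\delta+\sqrt\eps+\|h^2\|),\qquad\|h^2\|\le C\|h\|^{3/2}(\|h\|+\|\p_tu\|)^{1/2},$$
and so $\|\p_tu\|\le C(\delta+\sqrt\eps)$. On any disc of radius $3$ in the universal cover of the cylinder we conclude, using the Sobolev inequality for $h$, that
\begin{equation}\label{loc}
\|\nabla u\|_{L^2}+\|h\|_{L^8}+\|dK(u)\|_{L^4}\le C\sqrt\eps.
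\end{equation}

\emph{Step 2.} Fix a centre. For $\tau\ge1$ let $D_\tau$ be the disc of radius $e^{1-\tau}$, and put $m(\tau)=\int_{D_\tau}|\nabla u|^2$. Taking $\xi=\p_su$ in (\ref{floer}) gives
$$|\nabla u|^2\le C\,\omega(\p_tu,\p_su)+C'|dK|^2.$$
By Stokes' theorem and (\ref{loc}), $m\le C|\int_{\p D_\tau}p\cdot dq|+Ce^{-\tau}$.

The length $\ell$ of $u(\p D_\tau)$ satisfies $\ell^2\le-2\pi m'$. By (\ref{loc}) and the Cauchy--Schwarz inequality, the mean of $h$ on $\p D_\tau$ is at most $C\sqrt\tau$. Suppose that $\ell$ is less than a small constant depending on $Y$. Then $q(\p D_\tau)$ lies in a chart, and $|p|\le C\sqrt\tau$ on $\p D_\tau$. The coordinate variation of $p$ is at most $C\sqrt\tau\,\ell$, so $|\int p\cdot dq|\le C\sqrt\tau\,\ell^2$. If $\ell$ is not small, then $m\le C\ell^2$ by (\ref{loc}). In both cases
\begin{equation}\label{ode}
m\le-C\sqrt\tau\,m'+Ce^{-\tau}.
\end{equation}
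Integrating gives $m\le Ce^{-c\sqrt\tau}$. By the Poincar\'e inequality, the means of $h$ on $D_\tau$ and $D_{\tau+1}$ differ by at most $C\sqrt{m(\tau)}$. These differences are summable over integers $\tau$, so $h(u)\le C$ at the centre, and hence everywhere.

\emph{Step 3.} Now $u$ lies in a fixed compact set, so (\ref{ode}) holds without the factor $\sqrt\tau$. Thus $m\le Ce^{-c\tau}$, and $u$ is uniformly H\"older continuous by Morrey's lemma. In charts, (\ref{floer}) is then a first order linear elliptic system with uniformly H\"older coefficients and right side $dK(u)$. The interior $L^4$ estimate \cite{Mo} and (\ref{loc}) give $\|\nabla u\|_{L^4(D)}\le C\sqrt\eps$. The Sobolev embedding then gives $h\le C\sqrt\eps$. The last assertion follows from the Schauder estimates.
\end{proof}

Taking $Y=M$, $f=0$ and $\eps=1$ shows that $S^a$ is compact. The critical values of $A$ therefore form a closed set. It has measure zero, by Sard's theorem applied to local finite dimensional reductions. If $a$ is regular then $S^a$ is isolated, because the action along a cylinder near $S^a$ is bounded above by a critical value less than $a$ plus a small amount. Linear homotopies of metrics are continuations, so $Z^a$ is canonically independent of $g$.

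\subsection{A global model}

Embed $M$ isometrically in $\R^N$, with normal bundle $\nu$. Write points of a tubular neighbourhood as $Q=q+x$. The normal connection splits a covector $P$ at $Q$ into a horizontal part $p\in T^*_qM$ and a vertical part $y\in\nu_q$, and
$$P\cdot dQ=p\cdot dq+\ip y{\nabla x}.$$
This is a thickening $j_1$ of $T^*M$ with $\Lambda=TM$. Let $j_\eps$ be the thickening with fibre coordinates $(\eps^{-1/2}x,\eps^{1/2}y)$. The path $\eps\mapsto j_\eps$ identifies the spectra that these define.

Fix a small $\delta_0>0$ and choose the following objects.
\begin{itemize}
\item A cutoff function $\beta(Q)\in[0,1]$, supported in the tubular neighbourhood and equal to $1$ for $|x|\le\delta_0$.
\item A smooth function $f(Q)$, positive off $M$, equal to $\frac12|x|^2$ for $|x|\le\delta_0$ and to $\frac12|Q|^2$ near infinity.
\item A metric $\tilde g$ on $\R^{2N}$, Euclidean outside a compact set and equal to $|dq|^2+|\nabla p|^2+|\nabla x|^2+|\nabla y|^2$ on $O=\{|x|,|p|,|y|<\delta_0\}$.
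\end{itemize}
With $m_\eps(Q,P)=(Q,\eps P)$, put
$$H^\sharp=\beta\,(H(t,q,p)+\tfrac12|y|^2)+\tfrac12(1-\beta)|P|^2,\qquad\tilde H_\eps=H^\sharp-\eps^{-2}f,\qquad\tilde g_\eps=\eps^{-1}m_\eps^*\tilde g.$$
The function $H^\sharp$ satisfies (H1) and (H2) on $T^*\R^N$. On $m_\eps^{-1}O$, the pair $(\tilde H_\eps,\tilde g_\eps)$ is the thickened datum, for $j_\eps$ and mass $1/\eps$, of $(H,g_\eps)$, where $g_\eps=\eps^{-1}|dq|^2+\eps|\nabla p|^2$.

\begin{proposition}\label{trap}
Fix $a$. For small $\eps$, the finite energy cylinders of action at most $a$ for $(\tilde H_\eps,\tilde g_\eps)$ in $\R^{2N}$ are exactly those for $(H,g_\eps)$ in $T^*M$. They lie in $m_\eps^{-1}O$, and the mass $1/\eps$ is large for them.
\end{proposition}

\begin{proof}
Let $u$ be a cylinder of either kind, and put $v(s,t)=m_\eps u(\eps s,\eps t)$. Then $v$ has period $1/\eps$ and action at most $\eps a$. In the first case it solves (\ref{floer}) for $\tilde g$ and
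$$K=\eps^2H^\sharp(\eps t,Q,P/\eps)-f(Q).$$
In the second case it solves (\ref{floer}) for the Sasaki metric and $K=\eps^2H(\eps t,q,p/\eps)$. By (H1) and (H2), Lemma \ref{apriori} applies in both cases with constants independent of $\eps$. So $v$ lies in $O$ for small $\eps$. Moreover, the projection $z$ of $u$ to $T^*M$ satisfies, on each disc of radius $\eps$,
$$\|\Omega_z\|_{L^2}\le C\eps^{-1}\sup_D\|\nabla v\|^2_{L^4(D)}\le C<\kappa/\eps.$$
In the first case Lemma \ref{vanish} shows that $u$ lies in $T^*M$. The two equations agree on $T^*M\cap m_\eps^{-1}O$, which completes the proof.
\end{proof}

From now on $a$ is regular, $\eps$ is small enough for the level $a+1$, and $A$ is the action of $\tilde H_\eps$. By Proposition \ref{trap}, $Z^a$ is the spectrum of the set of \emph{all} finite energy cylinders in $\R^{2N}$ of action at most $a$. With $\eps$ fixed, Lemma \ref{apriori} for period $1$ shows that this set stays compact as the metric moves linearly from $\tilde g_\eps$ to any constant metric. We may therefore compute $Z^a$ with the Euclidean metric.

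Let $\cA$ be a convex combination of $A_n,\dots,A_m$, regarded as a function on $V_m$. By (H1) and the growth of $f$,
\begin{equation}\label{key}
\cA(u)-\ip P{\nabla_P\cA(u)}\ge c\|u\|^2-C,
\end{equation}
with constants independent of $n$, $m$ and $\eps\le1$.

\begin{lemma}\label{galerkin}
For any constant metric $b^{-1}$, the bounded flow lines of $-b\nabla\cA$ in $\{\cA\le a\}$ are bounded in $L^2_2$, uniformly in $n$, $m$ and $\cA$.
\end{lemma}

\begin{proof}
Such a flow line satisfies
$$b^{-1}\p_su+i\p_tu=\sum_k\lambda_k\bigl(\pi_k\nabla\tilde H_\eps(\pi_ku)+(1-\pi_k)\sigma u\bigr),\qquad|\nabla\tilde H_\eps(u)|\le C(1+|u|^2).$$
Repeat Step 1 of Lemma \ref{apriori}, using (\ref{key}) and $\|\pi_ku\|_{L^4}^2\le C\|u\|^{3/2}\|u\|_1^{1/2}$. This bounds $u$ in $L^2_1$ on unit cylinders $[s,s+1]\times\T$, and hence in $L^8$. The $\pi_k$ commute with derivatives and are uniformly bounded on $L^4(\T)$ and $L^8(\T)$, by the theorem of M.~Riesz. So the right side is bounded in $L^4$ on unit cylinders. The elliptic estimate bounds $u$, and hence all $\pi_ku$, in $L^4_1\subset C^0$. Two more iterations bound $u$ in $L^4_3\subset C^2$.
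\end{proof}

Fix $a_0<-C$, with $C$ as in (\ref{key}) and $a_0<a$. Write $V_n^a=V_n\cap\{A\le a\}$. Take for $B$ the intersection of $\{A\le a\}$ with a large ball in $L^2_2$. By Lemma \ref{galerkin}, $S_n$ consists of all bounded flow lines in $V_n^a$. By Lemmas \ref{galerkin} and \ref{reg}, there are no critical values of $\cA$ near $a$ when $n$ is large. By (\ref{key}) there are none below $a_0$, and $\|\nabla\cA\|\to\infty$ at infinity in $\{\cA\le a\}$. Lemma \ref{slab} therefore gives
\begin{equation}\label{model}
Z^a\simeq\Sigma^{-U_n}\Sigma^\infty_GI_n^a,\qquad I_n^a=V_n^a/V_n^{a_0}.
\end{equation}
The maps $Z^a\to Z^{a'}$ are induced by inclusion. Lemma \ref{slab} also applies to families in which $\cA$, $\eps$ or the constant metric varies.

\subsection{The comparison with the loop space}

By (\ref{key}), $\ip P{\nabla_P\cA}<0$ on $\{\cA\le a_0\}$. Also $\cA(Q,P)\to-\infty$ as $\|P\|\to\infty$. So for each $Q$, the set $\{P:\cA>a_0\}$ is a bounded star-shaped neighbourhood of $0$, with boundary transverse to the rays. For a compact invariant set $W\subset U_n$, collapsing the part of $W\times U_n$ in $V_n^{a_0}$ thus gives $W_+\wedge S^{U_n}$. If $W\times U_n\subset V_n^a$, we obtain an inclusion
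$$\iota:W_+\wedge S^{U_n}\to I_n^a.$$

\begin{lemma}\label{squeeze}
Let $W'\subset\operatorname{int}W$ be compact invariant subsets of $U_n$. Suppose that $\nabla_PA\ne0$ at all points $(Q,P)\in V_n^a$ with $Q\notin W'$. Then there is a $G$-map $\rho:I_n^a\to W_+\wedge S^{U_n}$ which is the inclusion over $W'$. If $a'\ge a$ and $W\times U_n\subset V_n^{a'}$, then $\iota\rho$ is $G$-homotopic to the inclusion $I_n^a\to I_n^{a'}$.
\end{lemma}

\begin{proof}
Choose an invariant cutoff $\chi(Q)$ which is $0$ near $W'$ and $1$ off the interior of $W$. Keeping $Q$ fixed, move along the lines of $-\nabla_PA$ so as to lower $A$ by $\min(\lambda\chi(Q)(a-a_0),A-a_0)$, for $0\le\lambda\le1$. This is possible because each fibre meets $\{A\ge a_0\}$ in a compact set. At $\lambda=1$, every point not over $W$ has reached level $a_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put
$$\cN(Q)=\|\dot Q\|^2+\eps^{-2}\int f(Q)\,dt,\qquad W^r=\{Q\in U_n:\cN(Q)\le r\},\qquad L^rM=\{\gamma\in LM:\|\dot\gamma\|^2\le r\}.$$
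We use two estimates whose constants are independent of $n$ and $\eps$. First, $H^\sharp\ge c|P|^2-C$ gives
\begin{equation}\label{up}
A(Q,P)\le C(1+\cN(Q)).
\end{equation}
Second, for $(Q,P)\in V_n$ and $a\ge0$,
\begin{equation}\label{down}
A(Q,P)\le a\ \text{ and }\ \nabla_PA=0\quad\Longrightarrow\quad\cN(Q)\le C(1+a).
\end{equation}
Indeed, at such a point (H1) gives $c\|P\|^2+\eps^{-2}\int f\le a+C$, and $\dot Q=\pi_n\p_PH^\sharp$ is bounded using (H2).

We also have $\|\pi_nQ-Q\|_\infty\le Cn^{-1/2}\|\dot Q\|$. So, once $r$ and $\eps$ are fixed and $n$ is large, $\pi_n$ maps all $L^2_1$ loops with $\cN\le r$ into $W^{r+1}$. For $a\ge C(2+r)$, (\ref{up}) lets us define
$$\iota\circ(\pi_n\wedge1):L^rM_+\wedge S^{U_n}\to I_n^a,\qquad(\gamma,P)\mapsto(\pi_n\gamma,P).$$
By (\ref{model}), this gives $\Psi:\Sigma^\infty_GL^rM_+\to Z^a$.

The homotopy class of $\Psi$ does not depend on $\eps$, because the formula defines a family of maps over any compact interval of small $\eps$. To see that it does not depend on $n$, use the same formula with $P\in U_m$ and the functions $\cA=(1-\lambda)A_n+\lambda A_m$. At $\lambda=1$ the map is homotopic to the one for $m$, by the straight line from $\pi_n\gamma$ to $\pi_m\gamma$. At $\lambda=0$ it is the product of the map for $n$ with the inclusion of the $P$-subspace of $V_m\ominus V_n$. That subspace can be tilted linearly onto the negative eigenspace of $A^0$ through negative definite subspaces, since $A^0$ is convex in $Q$. This is the identification (\ref{stab}). Thus the maps $\Psi$ are compatible as $r$ and $a$ increase, and they induce a map of telescopes $\Sigma_G^\infty(LM_+)\to Z(T^*M)$.

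It remains to construct inverses up to an increase of level. All the levels needed below are determined by constants independent of $\eps$ and $n$. We choose these levels first, then $\eps$, and then $n$.

By (\ref{down}), Lemma \ref{squeeze} gives $\rho:I_n^a\to W^r_+\wedge S^{U_n}$ for $r>C(1+a)$. If $r$ is large, both $\rho\iota$ and $\iota\rho$ are homotopic to inclusions.

For small $\eps$, the loops with $\cN\le r$ lie in the tube $|x|\le\delta_0$. The projection $q+x\mapsto q$ then defines $\mathrm{pr}:W^r\to L^{Cr}M$. The homotopy $\mathrm{pr}((1-\lambda)\gamma+\lambda\pi_n\gamma)$ joins $\mathrm{pr}\circ\pi_n$ to the inclusion $L^rM\to L^{C(r+1)}M$. The homotopy $\pi_n(q+\lambda x)$ joins $\pi_n\circ\mathrm{pr}$ to the inclusion $W^r\to W^{Cr+1}$.

All these maps and homotopies are equivariant. So $\Psi$ induces a bijection on the colimits of the equivariant homotopy groups $\pi_*^\Gamma$, for every closed $\Gamma\subset G$. It is therefore an equivalence of genuine $G$-spectra.
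\end{proof}

\begin{proof}[Proof of Theorem \ref{filtered}]
Under these hypotheses $H$ satisfies (H1) and (H2), and $\p_p^2H$ is uniformly positive definite \cite{AS}. The critical values of $\cE$ are those of the Hamiltonian action. The functional $\cE$ has a locally Lipschitz gradient and satisfies the Palais--Smale condition \cite{AS,AS2}.

Now $A$ is strongly concave in $P$. Define
$$E(Q)=\max_{P\in L^2}A(Q,P)\quad(Q\in L^2_1),\qquad E_n(Q)=\max_{P\in U_n}A(Q,P)\quad(Q\in U_n),$$
and write $\cL^r=\{E\le r\}$ and $U_n^r=\{E_n\le r\}$. Clearly $E_n\le E$ on $U_n$. Testing with a small multiple of $P=\dot Q$ gives $E,E_n\ge c\cN-C$. So for $r\le a+1$ and small $\eps$, these sublevel sets are uniformly bounded in $L^2_1$ and lie in the tube. There
$$E(q+x)=\cE(q)+\tfrac12\|\nabla_tx\|^2+\tfrac12\eps^{-2}\|x\|^2 .$$
Shrinking $x$ therefore retracts $\cL^r$ onto $\{\cE\le r\}$.

Choose $0<\eta<1$ such that $[a-\eta,a+\eta]$ contains no critical value of $\cE$. For large $n$ it contains none of $A|V_n$, and hence none of $E_n$. For levels in this interval, the inclusions among the $\cL^r$ are $G$-equivalences, and so are those among the $U_n^r$ and those among the $I_n^r$.

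Apply Lemma \ref{squeeze} with $W'=U_n^a$ and $W=U_n^{a+\eta}$. In the sequence
$$U^a_{n+}\wedge S^{U_n}\xrightarrow{\ \iota\ }I_n^a\xrightarrow{\ \rho\ }U^{a+\eta}_{n+}\wedge S^{U_n}\xrightarrow{\ \iota\ }I_n^{a+\eta}$$
both twofold composites are equivalences. Hence $\iota$ is an equivalence.

We next compare $U_n^r$ with $\cL^r$, using approximate convexity. Let $\bar Q$ be an average, for a probability measure, of loops which lie in a fixed $L^2_1$-bounded set and are within $\delta$ of each other in $C^0$. Then
\begin{equation}\label{jensen}
E(\bar Q)\le\text{(average of $E$)}+C\delta,
\end{equation}
and the same holds for $E_n$, uniformly in $n$. To prove this, test with the $P$ that maximizes $A(\bar Q,\cdot)$. It is bounded in $L^2$, the term $\int P\cdot\dot Q$ is linear in $Q$, and $|\p_Q\tilde H_\eps|\le C(1+|P|^2)$ on the tube.

The functional $E$ is continuous on $L^2_1$. It is also the supremum of the weakly continuous functions $A(\cdot,P)$, with $P$ a trigonometric polynomial. So $\cL^r$ is compact in $C^0$. For the same reason, every $C^0$-limit of loops $Q_n\in U_n^r$ lies in $\cL^r$. Thus each $C^0$-neighbourhood of $\cL^r$ contains $U_n^r$ for large $n$.

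Given $\delta>0$, cover $\cL^r$ by finitely many small $C^0$-balls, centred at trigonometric polynomials on which $E$ exceeds $r$ by only a small amount. Combine the centres using a partition of unity, and average the resulting map over $G$. By (\ref{jensen}) we obtain a $G$-map $\varphi$, from a $C^0$-neighbourhood of $\cL^r$ to some $U_m$, with
\begin{equation}\label{phi}
\|\varphi(Q)-Q\|_\infty\le\delta,\qquad E(\varphi(Q))\le r+\delta.
\end{equation}
For large $n$ it restricts to maps $\cL^r\to U_n^{r+\delta}$ and $U_n^r\to\cL^{r+\delta}$. By (\ref{jensen}), the composite of two such maps, in either order, is homotopic along straight lines to an inclusion, at level $r+C\delta$. Take $r=a-\eta$ and $C\delta\ll\eta$. Three consecutive maps of this kind then show, as above, that $\varphi:\cL^{a-\eta}\to U_n^a$ is a $G$-equivalence.

Define $\Psi^a$ by $\iota\circ(\varphi\wedge1)$ on $\{\cE\le a-\eta\}\simeq\{\cE\le a\}$. It is an equivalence. By (\ref{jensen}), any two maps satisfying (\ref{phi}) with $\delta$ small are homotopic. One $\varphi$ works on $\{\cE\le a-\eta\}$ for a whole compact interval of $\eps$, since $E$ is monotone in $\eps$. So, as in the previous proof, $\Psi^a$ is independent of $\varphi$, $\eps$ and $n$, and it is natural in $a$. After $a$ is increased, the straight line from $\varphi$ to $\pi_n$ identifies it with $\Psi$.
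\end{proof}

\begin{proof}[Proof of Theorem \ref{cyclo}]
We first make $r_k$ explicit. The map
$$\Delta_k(Q,P)(t)=(Q(kt),\,kP(kt))$$
identifies $V_n$ with $V_{kn}^{C_k}$. For $H=\frac12|p|^2$ it multiplies the action in $T^*M$ by $k^2$. Up to a constant change of speed, it identifies the Galerkin flow for $(g_{k\eps},j_{k\eps})$ and mass $R/k$ with the fixed part of the flow for $(g_\eps,j_\eps)$ and mass $R$. The induced equivalence of Conley indices is $r_k$.

The function $H^\sharp$ is now homogeneous of degree two in $P$, so
$$A_{\tilde H_\eps}\circ\Delta_k=k^2A_{\tilde H_{k\eps}}.$$
Moreover $\Delta_k$ pulls $\tilde g_\eps$ back to a multiple of $\tilde g_{k\eps}$, and the Euclidean metric back to a constant metric. Hence $\Delta_k$ respects the continuations used to obtain (\ref{model}). In that model $r_k$ is therefore the map
$$\Delta_k:I_n^a\ (\text{for }k\eps)\longrightarrow(I_{kn}^{k^2a})^{C_k}\ (\text{for }\eps),$$
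with the lower level $a_0$ scaled by $k^2$.

Let $\varphi$ be a map as in (\ref{phi}) defining $\Psi^{k^2a}$. Its restriction to the $k$-fold iterates again satisfies (\ref{phi}), and so defines $\Psi^a$. With these choices the square commutes, apart from multiplication by the positive scalar $k$ on $S^{U_n}$. This is equivariantly homotopic to the identity.
\end{proof}

\end{document}
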